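\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.15in]{geometry}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\U}{\mathcal U}
\DeclareMathOperator{\Rad}{Rad}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\supp}{supp}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{thma}{Theorem}
\renewcommand{\thethma}{\Alph{thma}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{An elementary approach to the ISR property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 46L10; Secondary 22D25, 43A07, 43A35}
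\keywords{Invariant von Neumann subalgebras, Characters, Amenable radical, Zero-two law}

\begin{abstract}
We give a short, self-contained proof of the theorem of Dudko and Jiang which derives invariant von Neumann subalgebras rigidity (ISR) from non-factorizability of the regular character. The proof uses neither the structure theorem for invariant subfactors nor the Furstenberg boundary. The center of an invariant subalgebra is controlled instead by the Cauchy--Schwarz inequality and a binomial estimate in $\ell^1(G)$. As a supplement, we use a theorem of Trofimov to show that every countable group with trivial amenable radical has the ISR property.
\end{abstract}

\maketitle

\section{Introduction}

Every normal subgroup $H$ of a countable discrete group $G$ gives a von Neumann subalgebra $L(H)\subseteq L(G)$ which is invariant under conjugation by $G$. Following Amrutam and Jiang \cite{aj}, one says that $G$ has the \emph{ISR property} if there are no other invariant subalgebras. The property is known for higher rank lattices \cite{kp}, for many negatively curved groups \cite{aj,cds}, for the finitary symmetric group \cite{jz} and for mixed identity-free groups \cite{akp}.

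Dudko and Jiang \cite{dj} found a general criterion in terms of characters. They call the regular character $\delta_e$ \emph{non-factorizable} if it is not a product of two characters which both differ from $\delta_e$. Our purpose is to give a simpler proof of their main theorem, \cite[Theorem 3.3]{dj}.

\begin{thma}[Theorem \ref{thm: main}]\label{thm: A}
Let $G$ be a countable group with non-factorizable regular character. Then the $G$-invariant subfactors of $L(G)$ are all of the form $L(H)$ with $H\lhd G$. If moreover the amenable radical of $G$ is trivial, then $G$ has the ISR property.
\end{thma}

In \cite{dj} the group is also assumed to be ICC and, in the second assertion, non-amenable. We do not use these assumptions.

The proof in \cite{dj} rests on two earlier theorems. The first, due to Chifan, Das and Sun \cite[Theorem 3.1]{cds}, attaches to an invariant subfactor $P$ a normal subgroup $H$ and a splitting $L(H)=P\bar\otimes(P'\cap L(H))$. The second, due to Amrutam, Hartman and Oppelmayer \cite[Theorem A]{aho}, places every amenable invariant subalgebra inside the algebra of the amenable radical. It is proved by restricting hypertraces to the Furstenberg boundary and applying Furman's description \cite{fur} of the kernel of the boundary action. Recent work takes the same two routes; see \cite{jl} and \cite[Proposition 5.5]{adjs}.

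We need neither theorem. For subfactors we keep the idea of \cite{dj}, which is to multiply the characters of $P$ and of its relative commutant. We compute this product directly on $G$, so there is no splitting to construct and non-factorizability need not be passed to a subgroup.

The new idea concerns the center. A partition of unity by projections $p_i\in L(G)$ defines a probability measure $\sum_i|\widehat{p_i}|^2$ on $G$. If a projection $p$ commutes with its conjugates and $\widehat p(g)\neq0$, then the partitions generated by these conjugates yield measures which overlap their $g$-translates by a fixed amount. Repeated convolution turns this overlap into almost invariance, and so $g$ lies in the amenable radical. Apart from basic facts on von Neumann algebras, the whole proof of Theorem \ref{thm: A} quotes only Reiter's condition for amenability.

With one further argument, the hypothesis on characters can be dropped from the second assertion.

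\begin{thma}[Theorem \ref{thm: general}]\label{thm: B}
Every countable group with trivial amenable radical has the ISR property.
\end{thma}

This statement is recorded as a conjecture in \cite[Section 6]{dj} and as an open problem in \cite{jx}, and we know of no earlier proof. It relies on a theorem of Trofimov \cite{tro}, and it plays no part in the proof of Theorem \ref{thm: A}.

Section \ref{sec: prelim} fixes notation. Theorem \ref{thm: A} is proved in Section \ref{sec: main} and Theorem \ref{thm: B} in Section \ref{sec: general}. We close with a question in Section \ref{sec: question}.

\section{Preliminaries}\label{sec: prelim}

Throughout, $G$ is a countable discrete group.

\subsection{Group von Neumann algebras}
Let $u_g$, $g\in G$, be the canonical unitaries of $L(G)$, and let $\tau$ be the canonical trace. The $u_g$ form an orthonormal basis for the inner product $\langle x,y\rangle=\tau(y^*x)$. We write $\widehat x(g)=\langle x,u_g\rangle$ and $\supp(x)=\{g:\widehat x(g)\neq0\}$. For a subgroup $H$, the algebra $L(H)$ consists of the elements supported in $H$.

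For a unital von Neumann subalgebra $P\subseteq L(G)$, the orthogonal projection $E_P:L(G)\to P$ is trace preserving, $P$-bimodular and completely positive \cite[\S 9.1]{ap}. We call $P$ \emph{invariant} if $u_gPu_g^*=P$ for all $g$. In that case $E_P$ commutes with conjugation by each $u_g$, and both $P'\cap L(G)$ and the center of $P$ are invariant.

\subsection{Characters}
A \emph{character} is a positive definite function $\phi:G\to\C$ which is constant on conjugacy classes and satisfies $\phi(e)=1$.

\begin{definition}[\cite{dj}]
The group $G$ has \emph{non-factorizable regular character} if, whenever characters $\phi,\psi$ satisfy $\phi\psi=\delta_e$, one of them equals $\delta_e$.
\end{definition}

As in \cite{jz}, an invariant subalgebra $P$ defines a character
\[
\phi_P(g)=\tau(E_P(u_g)u_g^*)=\|E_P(u_g)\|_2^2 .
\]
Indeed, $\phi_P$ is a normalized class function, and complete positivity gives
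\[
\sum_{i,j}\overline{\lambda_i}\lambda_j\phi_P(g_i^{-1}g_j)
=\tau\Big(\sum_{i,j}\overline{\lambda_i}\lambda_j\,u_{g_i}E_P(u_{g_i}^*u_{g_j})u_{g_j}^*\Big)\geq0 .
\]
Note that $\phi_P(g)=0$ exactly when $u_g\perp P$. In particular, $\phi_P=\delta_e$ forces $P=\C$.

\subsection{Measures and amenability}
In $\ell^1(G)$ we write convolution as juxtaposition and identify $g\in G$ with its point mass, so that $(g\nu)(s)=\nu(g^{-1}s)$. We denote the set of probability measures by $\Prob(G)$ and the pointwise minimum by $\wedge$.

By Reiter's condition, a group $R$ is amenable if for all $g_1,\dots,g_k\in R$ and $\delta>0$ some $\nu\in\Prob(R)$ satisfies $\|\nu-g_j\nu\|_1<\delta$ for every $j$. When $R$ is a subgroup of $G$, it suffices to find such a $\nu$ in $\Prob(G)$. One then pushes $\nu$ forward by the $R$-equivariant map $rt\mapsto r$, where $t$ runs over representatives of the right cosets of $R$. The \emph{amenable radical} $\Rad(G)$ is the largest amenable normal subgroup of $G$.

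\section{Groups with non-factorizable regular character}\label{sec: main}

The goal of this section is the following theorem. We deduce it from three lemmas.

\begin{theorem}\label{thm: main}
Suppose that $G$ has non-factorizable regular character, and let $P\subseteq L(G)$ be an invariant von Neumann subalgebra. If $P$ is a factor, or if $\Rad(G)=\{e\}$, then $P=L(H)$ for some $H\lhd G$.
\end{theorem}

\subsection{Invariant subfactors}
Item (1) below is a known observation; see \cite{cd} and \cite[Section 2]{aj}. Item (2) is the identity of \cite{dj}, now on all of $G$. The factorization of $u_g$ used to prove it also underlies \cite[Theorem 3.1]{cds}.

\begin{lemma}\label{lem: factor}
Let $P$ be invariant, and put $Q=P'\cap L(G)$ and $b_g=u_g^*E_P(u_g)$.
\begin{itemize}
\item[(1)] Each $b_g$ lies in $Q$. If all the $b_g$ are scalars, then $P=L(H)$ for some $H\lhd G$.
\item[(2)] If $P$ is a factor, then $\phi_P\phi_Q=\delta_e$.
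\end{itemize}
\end{lemma}

\begin{proof}
(1) For $x\in P$, applying $E_P$ to $u_gx=(u_gxu_g^*)u_g$ gives $E_P(u_g)x=u_gxu_g^*E_P(u_g)$, that is, $b_gx=xb_g$. If $b_g$ is a scalar, then $u_g$ is an eigenvector of the projection $E_P$, so $u_g\in P$ or $u_g\perp P$. If this holds for all $g$, then $P=L(H)$ for the normal subgroup $H=\{g:u_g\in P\}$.

(2) Let $g\neq e$ and suppose that $a=E_P(u_g)\neq0$. Then $b_g^*b_g=a^*a$ is a non-zero element of $P\cap Q=\C$. As $Q$ is finite, $b_g$ is invertible in $Q$, and $u_g=ab_g^{-1}$. For $y\in Q$ the element $E_P(b_g^{-1}y)$ commutes with $P$, so it is a scalar. Since $\tau(a)=\tau(u_g)=0$, we get
\[
\tau(u_gy)=\tau\big(aE_P(b_g^{-1}y)\big)=0 .
\]
Thus $u_g\perp Q$ and $\phi_Q(g)=0$.
\end{proof}

\subsection{The center}
We first pass from projections to measures. As a guide, note that if the $p_i$ below are the minimal projections of $L(V)$ for a finite abelian subgroup $V$, then $\mu$ is the uniform measure on $V$.

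\begin{lemma}\label{lem: overlap}
Let $p\in L(G)$ be a projection whose conjugates $u_w^*pu_w$, $w\in G$, commute with each other, and let $g\in\supp(p)$. Then there is $\varepsilon>0$ such that
\begin{equation}\label{eq: overlap}
\text{for every $\eta\in\Prob(G)$ some $\mu\in\Prob(G)$ satisfies }\ \|\eta\mu\wedge g\eta\mu\|_1\geq\varepsilon .
\end{equation}
\end{lemma}

\begin{proof}
Put $c=|\tau(u_gp)|=|\widehat p(g)|>0$. Given $\eta$, take a finite set $F\subseteq G$ with $\eta(F)\geq1/2$. Let $p_1,\dots,p_n$ be the minimal projections of the unital abelian algebra generated by $u_w^*pu_w$, $w\in F$. Set
\[
\mu=\sum_i|\widehat{p_i}|^2,\qquad \nu=\eta\mu=\sum_{w\in G}\sum_i\eta(w)\,|\widehat{u_wp_i}|^2 .
\]
The mass of $\mu$ is $\sum_i\tau(p_i)=1$. For $w\in F$, the projection $p$ is the sum of some of the $u_wp_iu_w^*$. Hence
\[
c\leq\sum_i|\tau(u_gu_wp_iu_w^*)|=\sum_i|\langle u_gu_wp_i,u_wp_i\rangle| .
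\]
Average over $w$, expand the inner products in the basis $(u_s)$, and apply the Cauchy--Schwarz inequality, first in $(w,i)$ and then in $s$:
\begin{align*}
\frac c2&\leq\sum_{s}\sum_{w,i}\eta(w)\,|\widehat{u_wp_i}(g^{-1}s)|\,|\widehat{u_wp_i}(s)|\\
&\leq\sum_s\sqrt{\nu(g^{-1}s)\nu(s)}\leq\sqrt{2\|\nu\wedge g\nu\|_1}.
\end{align*}
The last step uses $\alpha\beta\leq(\alpha+\beta)\min(\alpha,\beta)$ for $\alpha,\beta\geq0$. So we may take $\varepsilon=c^2/8$.
\end{proof}

The next lemma is a zero-two law for the amenable radical. Its binomial estimate is borrowed from the classical zero-two law \cite{os,fog}, and choosing convolution factors one after another is familiar from \cite{kv}.

\begin{lemma}\label{lem: zero-two}
If $g\in G$ satisfies \eqref{eq: overlap} for some $\varepsilon>0$, then $g\in\Rad(G)$.
\end{lemma}

\begin{proof}
For $f\in\ell^1(G)$ define
\[
\|f\|_*=\sup_{\eta\in\Prob(G)}\ \inf_{\mu\in\Prob(G)}\|f\eta\mu\|_1\leq\|f\|_1 .
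\]
Clearly $\|sf\|_*=\|f\|_*$ for $s\in G$, and $\|f\sigma\|_*\leq\|f\|_*\|\sigma\|_1$ for $\sigma\geq0$. Moreover, $\|\cdot\|_*$ is a seminorm. Indeed, given $\eta$ and $\delta>0$, choose $\mu$ with $\|f\eta\mu\|_1<\|f\|_*+\delta$, and then $\mu'$ with $\|f'\eta\mu\mu'\|_1<\|f'\|_*+\delta$. Convolution by $\mu'$ preserves the first estimate, so $\|f+f'\|_*\leq\|f\|_*+\|f'\|_*$.

Let $R=\{s\in G:\|e-s\|_*=0\}$. This is a normal subgroup, because
\[
e-s^{-1}t=s^{-1}\big((e-t)-(e-s)\big),\qquad e-tst^{-1}=t(e-s)t^{-1}.
\]
Given $s_1,\dots,s_k\in R$ and $\delta>0$, choose $\mu_1,\dots,\mu_k$ in turn so that $\|(e-s_j)\mu_1\cdots\mu_j\|_1<\delta$. Then $\mu_1\cdots\mu_k$ verifies Reiter's condition. Thus $R\subseteq\Rad(G)$, and it remains to show that $g\in R$.

Put $T=(e+g)/2$. Given $\eta$, take $\mu$ as in \eqref{eq: overlap}, and let $\sigma$ be the multiple of $g^{-1}\eta\mu\wedge\eta\mu$ with mass $\varepsilon$. Both $\sigma$ and $g\sigma$ are dominated by $\eta\mu$. So $\eta\mu=T\sigma+\rho$, where $\rho\geq0$ has mass $1-\varepsilon$. For every $f\in\ell^1(G)$ it follows that
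\[
\inf_{\mu'\in\Prob(G)}\|f\eta\mu'\|_1\leq\|f\eta\mu\|_*\leq\varepsilon\|fT\|_*+(1-\varepsilon)\|f\|_* .
\]
Taking the supremum over $\eta$ gives $\|f\|_*\leq\|fT\|_*$. By iteration,
\[
\|e-g\|_*\leq\|(e-g)T^n\|_1\leq2^{-n}\sum_{k=0}^{n+1}\left|\binom nk-\binom n{k-1}\right|
=2^{1-n}\binom n{\lfloor n/2\rfloor}.
\]
The right side tends to $0$, so $g\in R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}]
Suppose that $P$ is a factor, and let $Q=P'\cap L(G)$. By Lemma \ref{lem: factor}(2) and non-factorizability, $\phi_P=\delta_e$ or $\phi_Q=\delta_e$. In the first case $P=\C=L(\{e\})$. In the second case $Q=\C$, and Lemma \ref{lem: factor}(1) gives $P=L(H)$.

Now suppose that $\Rad(G)=\{e\}$. The center of $P$ is abelian and invariant. By Lemmas \ref{lem: overlap} and \ref{lem: zero-two}, each of its projections is supported in $\{e\}$, and so is a scalar. Hence $P$ is a factor and the previous paragraph applies.
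\end{proof}

\section{Groups with trivial amenable radical}\label{sec: general}

The proof of Theorem \ref{thm: A} is complete, and we turn to Theorem \ref{thm: B}. For a character $\phi$, let $N_\phi$ be the normal subgroup generated by $\{g:\phi(g)\neq0\}$. We will prove the following after two lemmas.

\begin{proposition}\label{prop: disjoint}
If $\Rad(G)=\{e\}$ and $\phi,\psi$ are characters with $\phi\psi=\delta_e$, then $N_\phi\cap N_\psi=\{e\}$.
\end{proposition}

\subsection{Two lemmas}
The first lemma tests both characters on commutators. An argument of this kind, for fixed point characters of $F_2$, is due to Hanfeng Li and appears in \cite[Subsection 3.4]{dj}.

\begin{lemma}\label{lem: cosets}
Let $\phi,\psi$ be non-negative characters with $\phi\psi=\delta_e$. Fix $0<c\leq1$, and put $X=\{\phi\geq c\}$ and $Y=\{\psi\geq c\}$. For an ultrafilter $\U$ on $X$, consider the subgroup
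\[
C_\U=\{g\in G:\ x\mapsto xgx^{-1}\text{ is constant on some member of }\U\}.
\]
Then $Y$ meets at most $c^{-8}$ left cosets of $C_\U$.
\end{lemma}

\begin{proof}
Let $\chi$ be a non-negative character, with GNS representation $\pi$ and cyclic unit vector $\xi$. For scalars $\lambda_j$ and group elements $s_j$ and $s_x$, pairing with $\xi$ gives
\begin{gather}
\sum_{i,j}\overline{\lambda_i}\lambda_j\chi(s_i^{-1}s_j)=\Big\|\sum_j\lambda_j\pi(s_j)\xi\Big\|^2\geq\Big|\sum_j\lambda_j\chi(s_j)\Big|^2,\label{eq: finite}\\
\lim_{x\to\U}\lim_{y\to\U}\chi(s_x^{-1}s_y)=\Big\|\lim_{x\to\U}\pi(s_x)\xi\Big\|^2\geq\Big(\lim_{x\to\U}\chi(s_x)\Big)^2,\label{eq: limit}
\end{gather}
where the limit of vectors is weak. Define
\[
\chi_\U(g)=\lim_{x\to\U}\lim_{y\to\U}\chi\big((xgx^{-1})^{-1}(ygy^{-1})\big).
\]
By \eqref{eq: limit}, $\chi_\U\geq\chi^2$ pointwise. For $g=s^{-1}t$ and $z=y^{-1}x$, the term under the limits equals $\chi\big((szs^{-1})^{-1}(tzt^{-1})\big)$. By \eqref{eq: finite}, this term minus the constant $\chi(z)^2$ is a positive definite function of $g$. Also $\lim_x\lim_y\phi(y^{-1}x)\geq c^2$ by \eqref{eq: limit}. Hence $\psi_\U$ and $\phi_\U-c^4$ are positive definite, and so is their product. Finally, $\phi\psi=\delta_e$ implies that $\phi_\U\psi_\U$ is the indicator function of $C_\U$.

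If $k_1,\dots,k_n\in Y$ lie in distinct left cosets of $C_\U$, we obtain
\[
n=\sum_{i,j}(\phi_\U\psi_\U)(k_i^{-1}k_j)\geq c^4\sum_{i,j}\psi_\U(k_i^{-1}k_j)\geq c^4\sum_{i,j}\psi^2(k_i^{-1}k_j)\geq c^8n^2,
\]
where the last step is \eqref{eq: finite} for the character $\psi^2$.
\end{proof}

An automorphism of a graph is \emph{bounded} if the distance from a vertex to its image is bounded over all vertices. We use the following theorem of Trofimov \cite{tro}; see \cite[Theorem 3.14]{mssw} for this formulation.

\begin{theorem}[Trofimov]\label{thm: trofimov}
Let a group $N$ act vertex-transitively by bounded automorphisms on a connected locally finite graph. Then the vertex set has an $N$-invariant partition into finite blocks such that the permutation group induced by $N$ on the set of blocks acts freely.
\end{theorem}

\begin{lemma}\label{lem: bounded}
Let a group $N$ be generated by a symmetric conjugation-invariant set $Y\ni e$. Suppose that $N$ acts on a set $\Omega$ with $|Y\omega|\leq D<\infty$ for all $\omega\in\Omega$. Then the image of $N$ in $\Sym(\Omega)$ is amenable.
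\end{lemma}

\begin{proof}
We first show that the orbits of $[N,N]$ are finite. Make an $N$-orbit into a graph by joining each $\omega$ to the other points of $Y\omega$. This graph is connected and locally finite. The group $N$ acts on it by automorphisms, and these are bounded because the generators are. Let $\overline N$ be the group induced on the blocks of Theorem \ref{thm: trofimov}. By freeness, the image of $Y$ in $\overline N$ has at most $D$ elements. Thus $\overline N$ has a finite conjugation-invariant generating set, so its center has finite index. By Schur's theorem \cite[10.1.4]{rob}, $[\overline N,\overline N]$ is then finite. Hence each $[N,N]$-orbit lies in finitely many blocks.

Next we show that the sizes of these orbits are bounded. The set $Z$ of commutators of pairs of elements of $Y$ is symmetric, contains $e$ and generates $[N,N]$. So the sets $Z^r\omega$ grow strictly with $r$ until they fill $[N,N]\omega$. If the sizes were unbounded, there would be points $\omega_n$ with $|Z^r\omega_n|>r$ for all $r\leq n$. Take ultrapowers $N^*,Y^*,Z^*,\Omega^*$ along a free ultrafilter on $\mathbb N$. The group $M=\langle Y^*\rangle\leq N^*$, acting on $\Omega^*$, satisfies the hypotheses of the lemma with the same $D$, and $Z^*\subseteq[M,M]$. But the point $\omega=(\omega_n)$ has $|(Z^*)^r\omega|>r$ for all $r$. This contradicts the first paragraph, applied to $M$.

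The image of $[N,N]$ therefore embeds in a Cartesian power of one finite symmetric group. Such a power is locally finite, since a finitely generated group has only finitely many homomorphisms to a given finite group. So the image of $N$ has a locally finite commutator subgroup, and is amenable.
\end{proof}

\subsection{Factorizations and the ISR property}

\begin{proof}[Proof of Proposition \ref{prop: disjoint}]
Replacing $\phi,\psi$ by the characters $|\phi|^2,|\psi|^2$, we may assume that both are non-negative. Let $c,X,Y$ be as in Lemma \ref{lem: cosets}. The sets $X$ and $Y$ are symmetric, conjugation-invariant and contain $e$. As $c\downarrow0$, the groups $\langle X\rangle$ and $\langle Y\rangle$ increase to $N_\phi$ and $N_\psi$. It is thus enough to show that the normal subgroup $K=\langle X\rangle\cap\langle Y\rangle$ is trivial.

Let $G$ act on $\Omega=\bigsqcup_\U G/C_\U$, where $\U$ runs over all ultrafilters on $X$. Since $YsC_\U=sYC_\U$ for $s\in G$, Lemma \ref{lem: cosets} gives $|Y\omega|\leq c^{-8}$ for all $\omega\in\Omega$. By Lemma \ref{lem: bounded}, the image of $K\subseteq\langle Y\rangle$ in $\Sym(\Omega)$ is amenable. As $\Rad(G)=\{e\}$, it remains to check that $K$ acts faithfully.

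Let $g\in K$ act trivially, so that $g\in C_\U$ for all $\U$. Then the map $x\mapsto xgx^{-1}$ takes finitely many values on $X$, for otherwise some ultrafilter would contain the complements of all its fibers. The number of values is the same for every conjugate of $g$. Hence Lemma \ref{lem: bounded} applies to the action of $\langle X\rangle$ by conjugation on the conjugacy class $g^G$. The normal subgroup $R=\langle g^G\rangle$ lies in $\langle X\rangle$, and the kernel of its action on $g^G$ is its center. So $R$ is amenable, and $g=e$.
\end{proof}

\begin{theorem}\label{thm: general}
If $\Rad(G)=\{e\}$, then $G$ has the ISR property.
\end{theorem}

\begin{proof}
Let $P$ be invariant, and put $Q=P'\cap L(G)$, $\phi=\phi_P$ and $\psi=\phi_Q$. Then $P\subseteq L(N_\phi)$ and $Q\subseteq L(N_\psi)$. By Lemmas \ref{lem: overlap} and \ref{lem: zero-two}, $P$ is a factor. Lemma \ref{lem: factor}(2) and Proposition \ref{prop: disjoint} now give $N_\phi\cap N_\psi=\{e\}$. If $b_g=u_g^*E_P(u_g)$ is non-zero, then $g\in N_\phi$, and so $b_g\in L(N_\phi)\cap Q=\C$. We conclude by Lemma \ref{lem: factor}(1).
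\end{proof}

\begin{remark}
The indicator function of a normal subgroup is a character. By Proposition \ref{prop: disjoint}, a group with trivial amenable radical therefore has non-factorizable regular character exactly when any two non-trivial normal subgroups intersect non-trivially. In particular, non-abelian free groups have this property, which answers a question in \cite[Subsection 3.4]{dj}.
\end{remark}

\section{A further question}\label{sec: question}

Lemma \ref{lem: zero-two} gives no information when $G$ is amenable. One source of invariant abelian subalgebras is the center of $L(H)$ for $H\lhd G$, and we do not know whether such a center must always be present.

\begin{question}
Suppose that $L(G)$ has an invariant abelian von Neumann subalgebra other than $\C$. Is there a normal subgroup $H\lhd G$ such that $L(H)$ is not a factor?
\end{question}

\begin{thebibliography}{99}

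\bibitem{adjs} T. Amrutam, A. Dudko, Y. Jiang and A. Skalski, \emph{Invariant von Neumann subalgebras of crossed products and tensor products}, arXiv:2610.19023.

\bibitem{aho} T. Amrutam, Y. Hartman and H. Oppelmayer, \emph{On the amenable subalgebras of group von Neumann algebras}, arXiv:2309.10494.

\bibitem{aj} T. Amrutam and Y. Jiang, \emph{On invariant von Neumann subalgebras rigidity property}, arXiv:2205.10700.

\bibitem{akp} T. Amrutam, M. Klisse and M. Pagliero, \emph{Inner $\mathrm C^*$-selfless groups}, arXiv:2610.40198.

\bibitem{ap} C. Anantharaman and S. Popa, \emph{An introduction to $\mathrm{II}_1$ factors}, book manuscript.

\bibitem{cd} I. Chifan and S. Das, \emph{Rigidity results for von Neumann algebras arising from mixing extensions of profinite actions of groups on probability spaces}, Math. Ann. \textbf{378} (2020).

\bibitem{cds} I. Chifan, S. Das and B. Sun, \emph{Invariant subalgebras of von Neumann algebras arising from negatively curved groups}, arXiv:2207.13775.

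\bibitem{dj} A. Dudko and Y. Jiang, \emph{A character approach to the ISR property}, arXiv:2410.14517.

\bibitem{fog} S. R. Foguel, \emph{Iterates of a convolution on a non abelian group}, Ann. Inst. H. Poincar\'e Sect. B \textbf{11} (1975), 199--202.

\bibitem{fur} A. Furman, \emph{On minimal strongly proximal actions of locally compact groups}, Israel J. Math. \textbf{136} (2003).

\bibitem{jl} Y. Jiang and H. Li, \emph{Classification of invariant subalgebras in a class of factors with property (T)}, arXiv:2601.06353.

\bibitem{jx} Y. Jiang and Q. Xu, \emph{Factors with prescribed number of invariant subalgebras not arising from subgroups}, arXiv:2605.01795.

\bibitem{jz} Y. Jiang and X. Zhou, \emph{An example of an infinite amenable group with the ISR property}, arXiv:2312.08061.

\bibitem{kv} V. A. Kaimanovich and A. M. Vershik, \emph{Random walks on discrete groups: boundary and entropy}, Ann. Probab. \textbf{11} (1983).

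\bibitem{kp} M. Kalantar and N. Panagopoulos, \emph{On invariant subalgebras of group $C^*$ and von Neumann algebras}, Ergodic Theory Dynam. Systems \textbf{43} (2023).

\bibitem{mssw} A. Margolis, S. Shepherd, E. Stark and D. Woodhouse, \emph{Graphically discrete groups and rigidity}, arXiv:2303.04843.

\bibitem{os} D. Ornstein and L. Sucheston, \emph{An operator theorem on $L_1$ convergence to zero with applications to Markov kernels}, Ann. Math. Statist. \textbf{41} (1970).

\bibitem{rob} D. J. S. Robinson, \emph{A course in the theory of groups}, 2nd ed., Springer, 1996.

\bibitem{tro} V. I. Trofimov, \emph{Automorphisms of graphs and a characterization of lattices}, Math. USSR-Izv. \textbf{22} (1984), 379--391.

\end{thebibliography}

\end{document}
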